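# Separable first countable countably compact spaces can all be compact

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that it is consistent, relative to ZFC, that every separable, first countable, countably compact Hausdorff space is compact. This settles a problem of Nyikos. In the same model every product of first countable, countably compact spaces is countably compact, so the Scarborough–Stone problem for first countable spaces is independent of ZFC. The model is a c.c.c. extension with $\mathfrak b=\aleph_2<\mathfrak s=\mathfrak c=\aleph_3$. No smaller value of the continuum is possible.

## 0. Introduction

All spaces are Hausdorff. A first countable space is countably compact iff every sequence in it has a convergent subsequence, and such a space is regular. We are interested in how far the existence of convergent subsequences is from compactness.

This distance is measured by cardinal characteristics. The splitting number $\mathfrak s$ is the least number of bounded sequences that do not converge along a common infinite set. The number $\mathfrak b$ is the least size of a subset of ${}^\omega\omega$ that is unbounded under eventual dominance. The number $\mathfrak t$ is the least length of a $\subseteq^*$-decreasing sequence of infinite sets without an infinite pseudo-intersection. Mildenberger and Shelah [MS] replaced subsequences by Toeplitz matrices and showed that the resulting number $\chi$ can exceed $\mathfrak s$. Here we return to one of the problems on subsequences for which these characteristics were developed; see [vD].

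**Problem** (Nyikos [Ny]). Does ZFC prove that there is a separable, first countable, countably compact space which is not compact?

There is such a space if $\mathfrak t=\aleph_1$ [FR], and also if $\mathfrak b=\mathfrak c$ [vD]. So there is one whenever $\mathfrak c\le\aleph_2$. Compactness was known to follow consistently from additional properties: under $\mathrm{MA}+\neg\mathrm{CH}$ when closed sets are $G_\delta$ [We], and under PFA when the space is normal [BNZ]. To our knowledge the problem itself has remained open.

**Main Theorem.** *If ZFC is consistent, then so is ZFC together with $\mathfrak b=\aleph_2$, $\mathfrak s=\mathfrak c=\aleph_3$ and the statement that every separable, first countable, countably compact space is compact.*

Scarborough and Stone [SS] asked whether products of sequentially compact spaces are countably compact. There are Hausdorff counterexamples in ZFC [NV], and first countable ones under $\mathfrak b=\mathfrak c$ [vD]; see also [DP]. Our model has no first countable counterexample. We do not decide the question for arbitrary regular spaces.

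The plan is as follows. In the model there are $\aleph_2$ *bands* in $\omega\times\omega$ such that every set with infinitely many infinite columns meets all sufficiently late bands infinitely. Hence a double sequence in a first countable, countably compact space cannot converge to different points along cofinally many bands. Given a separable non-compact space of this kind, we force such a double sequence. Section 1 gives the combinatorics that protects the bands, Section 2 the forcing, and Section 3 the iteration. Section 4 treats the spaces.

Several ideas have predecessors. Ultrafilters whose Mathias forcing preserves unboundedness were constructed in [Ca], [BS] and [FS]. Lemma 1.6 is in the tradition of Nash-Williams [NW] and of the tree-like ultrafilters of [La] and [DT]. Saturating ultrafilters are studied in [FN]. Section 4 adapts Morley sequences from model theory and uses the classical free sequence argument. As in [MS], the main step is to make all late combinations of finite pieces look alike to a given name.

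We write $p\le q$ when $q$ is the stronger condition. Throughout, $\kappa=\aleph_2$ and $\lambda=\aleph_3$. A finite set is *far out* if it lies above a bound depending only on the data fixed so far. The empty set is always far out.

## 1. Large sets

Let $V$ satisfy GCH and $\diamondsuit(\{\alpha<\lambda:\operatorname{cf}\alpha=\kappa\})$; for example, $V=L$. We shall define a finite support c.c.c. iteration of length $\lambda$. The model after $\delta$ steps is called $V_\delta$.

The first $\kappa$ steps add partitions $\Pi_\xi\in V_{\xi+1}$ of $\omega$ into intervals. Let $\Pi_0$ consist of the singletons. For $\xi>0$ use Laver forcing relative to the filter generated by the cofinite sets and the sets of left endpoints of the earlier partitions. The generic set, together with $0$, is the set of left endpoints of $\Pi_\xi$. Then, for $0<\xi<\kappa$:

- if $\eta<\xi$, almost every $\Pi_\xi$-interval is a union of $\Pi_\eta$-intervals;
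- if $h\in V_\xi\cap{}^\omega\omega$, almost every $I\in\Pi_\xi$ satisfies $h(\min I)\le\max I$;
- $V_\xi$ satisfies CH.

Write $x\sim_\xi y$ if $x$ and $y$ lie in one $\Pi_\xi$-interval. Let $\Pi_\xi(Y)$ be the union of the $\Pi_\xi$-intervals meeting $Y$. The $\xi$-th *band* is
$$A_\xi=\{(n,v): n<v,\ n\sim_{\xi+1}v,\ n\not\sim_\xi v\}.$$
Its columns are finite. In this section and the next we work in any c.c.c. extension of $V_\kappa$.

**Definition 1.1.** (a) Let $\mathcal C$ be a set of families of non-empty finite subsets of $\omega$. An infinite set is *$\mathcal C$-large* if each of its tails contains a member of each $K\in\mathcal C$. A family $\mathcal G$ of non-empty finite sets is a *bar over $\mathcal C$* if every $\mathcal C$-large set contains a member of $\mathcal G$. For countable $\mathcal C$ this is $\Pi^1_1$, hence absolute.

(b) Let $\mathcal G{\restriction}\Pi$ consist of the members of $\mathcal G$ that lie inside one $\Pi$-interval. By recursion put
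$$\mathcal K_{<\xi}=\{[\omega]^1\}\cup\bigcup_{\eta<\xi}\mathcal K_\eta ,$$
and let $\mathcal K_\xi$ consist of all $\mathcal G{\restriction}\Pi_{\xi+1}$ such that, in $V_{\xi+1}$, $\mathcal G$ is a bar over a countable subset of $\mathcal K_{<\xi}$. Note that $\mathcal K_{<\xi}\in V_{\xi+1}$.

(c) Let $\mathcal K=\mathcal K_{<\kappa}$. *Large* means $\mathcal K$-large.

**Fact 1.2.** *Let $\gamma<\kappa$ and $K,L\in\mathcal K_{<\gamma}$.*

(a) *Far-out members of $K$ lie inside one $\Pi_\gamma$-interval.*

(b) *$\omega$ is large, and every large set contains far-out $n,v$ with $(n,v)\in A_\gamma$.*

(c) *Some family in $\mathcal K_{<\gamma}$ is above $K$ and $L$, meaning that each of its members contains members of both.*

(d) *There is a family in $\mathcal K_{<\gamma}$ such that every $2$-colouring of any of its members has a monochromatic subset in $K$.*

*Consequently, if $Y\cup Y'$ is large, then $Y$ or $Y'$ is large.*

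*Proof.* Part (a) is clear. For the other parts use induction, the case of singletons being trivial. Let $K=\mathcal G{\restriction}\Pi_{\xi+1}$, where $\mathcal G$ is a bar over $\mathcal C$.

(b) Since $\omega$ is $\mathcal C$-large, there is $h\in V_{\xi+1}$ such that every $[m,h(m)]$ contains a member of $\mathcal G$. So almost every $\Pi_{\xi+1}$-interval contains one. For the second assertion, the pairs meeting two $\Pi_\gamma$-intervals form a bar.

(c) We may assume $L\in\mathcal K_{<\xi+1}$. Take the sets containing a member of $\mathcal G$ and a member of the bar defining $L$ (of $L$ itself, if $L\in\mathcal K_{<\xi}$). Restrict this bar to $\Pi_{\xi+1}$.

(d) In $V_{\xi+1}$, close $\mathcal C$ under witnesses for (c) and (d). Then every $2$-colouring of a $\mathcal C$-large set has a $\mathcal C$-large colour class. By König's lemma, the finite sets all of whose $2$-colourings have a monochromatic member of $\mathcal G$ form a bar. Restrict it to $\Pi_{\xi+1}$. $\square$

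**Definition 1.3.** For $h\in{}^\omega\omega$, let $Z_\gamma(h)$ be the set of $k$ such that $h(k)$ is at most the last point of the $\Pi_\gamma$-interval of $k$. We call $h$ *tame* if $\Pi_\gamma(Z_\gamma(h))$ is large for some $\gamma<\kappa$. It is then large for all greater $\gamma$.

In $V_\kappa$ all functions are tame.

**Lemma 1.4.** *Assume that all functions are tame. Then for every large $Y$ and every $h$ there is $\gamma$ such that $Y\cap Z_\gamma(h)$ is large.*

*Proof.* For a sequence $\bar L=\langle L_n:n<\omega\rangle$ in $\mathcal K$, choose $h_{\bar L}(k)$ so that, for each $n\le k$, there is $E\in L_n$ with $E\subseteq Y\setminus k$ and $\max(E\cup h[E])\le h_{\bar L}(k)$. Each $V_\xi$, $\xi<\kappa$, has only $\aleph_1$ reals. So there is $\gamma$ of cofinality $\omega_1$ such that $\Pi_\gamma(Z_\gamma(h_{\bar L}))$ is large for every sequence $\bar L\in V_\gamma$ in $\mathcal K_{<\gamma}$. From now on $\bar L$ ranges over these sequences.

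Say that $U$ *$\bar L$-fills* $F$ if $U\cap I$ contains a member of $L_{\min I}$ for each $I\in\Pi_\gamma$ meeting $F$. The set $Y\cap Z_\gamma(h)$ $\bar L$-fills the large set $\Pi_\gamma(Z_\gamma(h_{\bar L}))$. So it suffices to prove the following by induction on $\xi\ge\gamma$.

> For each $K\in\mathcal K_{<\xi}$ there are $K^+\in\mathcal K_{<\xi}$ and $\bar L$ such that, if $F\in K^+$ is far out and $U$ $\bar L$-fills $F$, then $U\cap\Pi_\gamma(F)$ contains a member of $K$.

For $\xi=\gamma$ take $K^+=[\omega]^1$ and $L_n=K$. Limit steps are trivial.

Let $K=\mathcal G{\restriction}\Pi_{\xi+1}$, with $\mathcal G$ a bar over $\{K_j:j<\omega\}$. In $V_{\xi+1}$ choose $K_j^+$ and $\bar L^j$ for each $K_j$. By the c.c.c., the $\bar L^j$ lie in a countable set of $V_\gamma$. By 1.2(c) there is therefore $\bar L$ such that, for each $j$, $L_n$ is above $L^j_n$ for almost all $n$.

A set that $\bar L$-fills a $\{K^+_j:j<\omega\}$-large set is $\{K_j:j<\omega\}$-large. By König's lemma, the sets $F$ such that every $U\subseteq\Pi_\gamma(F)$ which $\bar L$-fills $F$ contains a member of $\mathcal G$ form a bar over the $K_j^+$. Its restriction to $\Pi_{\xi+1}$ serves as $K^+$. $\square$

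**Definition 1.5.** Fix $\zeta<\kappa$.

(a) A *move* is a tuple $(n,v,\dots)$ of natural numbers, with *label* $n$ and *place* $v$. A finite set of moves is *thin* if any two distinct moves in it with $\sim_\zeta$-equivalent places both have label $0$.

(b) A *$\zeta$-family* is a collection $H$ of finite sets of moves such that $t\in H$ iff all thin subsets of $t$ are in $H$. Put
$$H/t=\{u:t\cup u'\in H\},$$
where $u'$ is the part of $u$ placed after all $\Pi_\zeta$-intervals used by $t$. This is a $\zeta$-family, and it is non-empty iff $t\in H$.

(c) For the rest of this section fix $r<\omega$ and use the moves in $(r+1)\times\omega$. Write $t_n=\{v:(n,v)\in t\}$.

- A finite set $E$ is *full* for $H$ if $(r+1)\times E\in H$.
- $t$ is *$K$-rich* if $t_0\in K$ and $\Pi_\zeta(t_n)=\Pi_\zeta(t_0)$ for all $n\le r$.
- $H$ *avoids $K$ on $Y$* if no $K$-rich $t\subseteq(r+1)\times Y$ belongs to $H$.

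For $r=0$ these notions do not depend on $\zeta$, and a $\zeta$-family is just a hereditary family of finite sets.

**Lemma 1.6.** *For all $\zeta$, $r$ and $K\in\mathcal K$ there is $K'\in\mathcal K$ with the following property. For all $L\in\mathcal K$ and $l<\omega$ there is $L'\in\mathcal K$ whose far-out members $F$ satisfy:*

$(*)$ *For any $\zeta$-families $H_1,\dots,H_l$, the set $F$ contains either a member of $K$ that is full for all $H_i$, or a member of $L$ on which some $H_i$ avoids $K'$.*

*Proof.* Statement $(*)$ concerns only the traces of the $H_i$ on $F$, so it is absolute. Say that $K'$ *controls $K$ at $\gamma$* if $K,K'\in\mathcal K_{<\gamma}$ and the conclusion holds with $L,L'$ ranging over $\mathcal K_{<\gamma}$. We show by induction on $\gamma\ge\zeta$ that every $K\in\mathcal K_{<\gamma}$ is controlled at $\gamma$, and that control at a stage in $[\zeta,\gamma]$ implies control at $\gamma$. We run the induction first for $r=\zeta=0$ and then in general. Limit steps are trivial.

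*Subclaim 1.* Every $K\in\mathcal K_{<\zeta}$ is controlled at $\zeta$.

Why? For $r=\zeta=0$, singletons control singletons. In general let $K'$ control $K$ at $\zeta$ in the case $r=0$. Given $L$ and $l$, take $L_1$ above $L$ and above the family provided by that case. By 1.2(d), take $L'$ such that colourings of its members with $2^{rl}$ colours have monochromatic subsets in $L_1$.

A far-out $F\in L'$ lies in one $\Pi_\zeta$-interval. Colour $v\in F$ by the set of $(i,n)$ with $n\geq1$ and $\{(n,v)\}\in H_i$, and take a monochromatic $F_1\in L_1$. If some $(i,n)$ is missing from the colour, then $H_i$ avoids $K'$ on $F_1$. Otherwise membership in the $H_i$ depends, on $F_1$, only on $t_0$, and the case $r=0$ applies.

We now pass from $\gamma$ to $\gamma+1$. We work so far out that $\Pi_\zeta$ refines $\Pi_\gamma$. Call a countable $\mathcal C\subseteq\mathcal K_{<\gamma}$ from $V_{\gamma+1}$ *closed* if it contains witnesses for 1.2(c), a controller at $\gamma$ for each of its members, and an appropriate $L'$ for each controlling pair in $\mathcal C$, each $L\in\mathcal C$ and each $l$. Every countable subset of $\mathcal K_{<\gamma}$ from $V_{\gamma+1}$ is contained in a closed one.

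Relative to a closed $\mathcal C$, call $H$ *$\mathcal B$-dense on $Y$* if it avoids $\mathcal B$ on no $\mathcal C$-large subset of $Y$. Say that $\mathcal B$ *governs* $\mathcal G$ if, whenever finitely many $H_i$ are $\mathcal B$-dense on a $\mathcal C$-large $Y$, the set $Y$ contains a member of $\mathcal G$ that is full for all of them.

*Subclaim 2.* If $K,K'\in\mathcal C$ and $K'$ controls $K$ at $\gamma$, then $K'$ governs $K$.

Why? Suppose $Y$ contains no member of $K$ full for all $H_i$. By $(*)$ we find far-out sets $b_n\subseteq Y$, inside distinct $\Pi_\gamma$-intervals, such that $b_n$ contains members of the first $n$ families in $\mathcal C$ and some $H_i$ avoids $K'$ on $b_n$. One $i$ occurs infinitely often, and the union of the corresponding $b_n$ is $\mathcal C$-large. A far-out $K'$-rich set lives in one $\Pi_\gamma$-interval, so $H_i$ avoids $K'$ on this union. Thus $H_i$ is not $K'$-dense on $Y$.

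*Subclaim 3.* Let $\mathcal G\in V_{\gamma+1}$ be a bar over a closed $\mathcal C_0$. There is a bar $\mathcal B\in V_{\gamma+1}$ over $\mathcal C_0$ that governs $\mathcal G$ relative to every closed $\mathcal C\supseteq\mathcal C_0$.

Why? List $\mathcal C_0$ as $\langle K_n:n<\omega\rangle$ with infinite repetitions, and choose controllers $K_n'\in\mathcal C_0$. Call $s\in{}^n\omega$ *terminal* if, whenever $E_0<\dots<E_{n-1}$ with $E_j\in K_j$ and $\max E_j\le s(j)$, the union of the $E_j$ contains a member of $\mathcal G$. By König's lemma the non-terminal sequences form a well-founded tree.

For $s$ of length $n$, let $\mathcal G_s$ consist of the unions $E_n\cup\dots\cup E_{n'-1}$ such that the sets $E_j\in K_j$ lie in $\Pi_\gamma$-intervals $I_n<\dots<I_{n'-1}$ and $s^\frown\langle\max I_j:n\le j<n'\rangle$ is terminal. We allow the empty union when $s$ is terminal. Define $\mathcal B_s$ in the same way from the $K_j'$. Then $\mathcal B=\mathcal B_\emptyset$ is a bar over $\mathcal C_0$, and every member of $\mathcal G_\emptyset$ contains a member of $\mathcal G$.

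We show by induction on the tree that $\mathcal B_s$ governs $\mathcal G_s$. For terminal $s$ this holds because dense families are non-empty. Let $s$ be non-terminal of length $n$, and let the $H_i$ be $\mathcal B_s$-dense on $Y$.

First choose a $\mathcal C$-large $Y_1\subseteq Y$ with this property: for each $i$, each $I\in\Pi_\gamma$ and each non-empty $t$ placed in $Y_1\cap I$, the family $H_i/t$ either is $\mathcal B_{s^\frown\max I}$-dense on $Y_1$ or avoids $\mathcal B_{s^\frown\max I}$ on the part of $Y_1$ after $I$. To do so, choose the pieces $Y_1\cap I$ one at a time, and after each choice shrink the remaining $\mathcal C$-large set finitely often.

Let $H_i^+$ consist of those $t$ such that $H_i/t'$ is $\mathcal B_{s^\frown\max I}$-dense on $Y_1$ whenever $t'\subseteq t$ is thin, non-empty and placed in a single $I\in\Pi_\gamma$. This is a $\zeta$-family. Every $\mathcal C$-large subset of $Y_1$ carries a $\mathcal B_s$-rich member of $H_i$. The part of that member in its first $\Pi_\gamma$-interval is $K'_n$-rich, and by the choice of $Y_1$ it lies in $H_i^+$. So $H_i^+$ is $K_n'$-dense on $Y_1$.

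By Subclaim 2 there is $E\in K_n$, inside some $Y_1\cap I$, that is full for all $H_i^+$. Apply the induction hypothesis to the finitely many families $H_i/t'$ with $t'$ thin, non-empty and placed in $E$. We get $E'\in\mathcal G_{s^\frown\max I}$, inside $Y_1$ and after $I$, that is full for all of them. Then $E\cup E'\in\mathcal G_s$ is full for all $H_i$.

*Subclaim 4.* The induction hypothesis holds at $\gamma+1$.

Why? If $K'$ controls $K$ at $\gamma$, put $\mathcal G=K$ and $\mathcal B=K'$. If $K=\mathcal G{\restriction}\Pi_{\gamma+1}\in\mathcal K_\gamma$, take $\mathcal B$ from Subclaim 3 and put $K'=\mathcal B{\restriction}\Pi_{\gamma+1}$.

Given $L\in\mathcal K_{<\gamma+1}$, let $\mathcal L$ be its defining bar, or $L$ itself if $L\in\mathcal K_{<\gamma}$. Take a closed $\mathcal C$ relative to which $\mathcal B$ governs $\mathcal G$ and over which $\mathcal L$ is a bar. For all $H_1,\dots,H_l$, every $\mathcal C$-large set contains a member of $\mathcal G$ full for all $H_i$, or a member of $\mathcal L$ on which some $H_i$ avoids $\mathcal B$. The space of $l$-tuples of $\zeta$-families is compact. So the finite sets that have this property for all $l$-tuples form a bar. Its restriction to $\Pi_{\gamma+1}$ serves as $L'$. $\square$

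We fix in $V_\kappa$ such a $K'=K'(\zeta,r,K)$ for all $\zeta,r,K$.

## 2. A $\sigma$-centred forcing

**Definition 2.1.** An *$r$-array* is a function from a finite subset of $\omega$ to ${}^r\omega$. An *$r$-rule* is a non-empty set of $r$-arrays that is closed under restriction.

A rule $\Lambda$ is *local* if there is an interval partition, eventually equal to some $\Pi_\xi$, such that an array belongs to $\Lambda$ whenever all its restrictions to the intervals do. We write $\Lambda\subseteq^*\Lambda'$ if all members of $\Lambda$ with far-out domain are in $\Lambda'$.

An $r$-tuple $\bar e$ from ${}^\omega\omega$ *satisfies $\Lambda$ on $Z$* if $\bar e{\restriction}F\in\Lambda$ for all finite $F\subseteq Z$. Given an ultrafilter $W$, it *satisfies $\Lambda$* if it does so on some $Z\in W$. Substituting a shorter tuple $\bar e$ into the first or the last coordinates gives rules $\Lambda(\bar e,\cdot)$ and $\Lambda(\cdot,\bar e)$. They are local if $\Lambda$ is.

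**Definition 2.2.** An ultrafilter $W$ on $\omega$ is *suitable* if the following hold.

- **(W1)** Its members are large, and any $\aleph_1$ of them have a pseudo-intersection in $W$.
- **(W2)** For every $h$ there is $\gamma$ with $Z_\gamma(h)\in W$.
- **(W3)** Let $H_1,H_2$ be $\zeta$-families on $(r+1)\times\omega$ and let $K\in\mathcal K$. If some set in $W$ contains no member of $K$ that is full for both, then one of them avoids $K'(\zeta,r,K)$ on a set in $W$.
- **(W4)** Given $\aleph_1$ local $1$-rules, if any finitely many are satisfied by one function, then all are satisfied by one function.

For the rest of this section let $W$ be suitable.

**Fact 2.3.** (a) *$\mathfrak b=\kappa$.*

(b) *For every $g$ and all large $\eta<\kappa$, the set of $v$ with $g(\min\Pi_\eta(\{v\}))\le v$ is in $W$.*

(c) *If $R\subseteq\omega\times\omega$ has infinitely many infinite columns, then $R\cap A_\eta$ is infinite for all large $\eta<\kappa$.*

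(d) *If $\mathcal G$ is a bar over a countable subset of $\mathcal K$, there are $K\in\mathcal K$ and $Z\in W$ such that every member of $K$ inside $Z$ contains a member of $\mathcal G$.*

*Proof.* (a) For $\aleph_1$ increasing functions $h$, take one $\gamma$ and one $Z\in W$ with $Z\subseteq^*Z_\gamma(h)$ for all of them. They are dominated by $n\mapsto\max\Pi_\gamma(\{\min(Z\setminus n)\})$. By (W2), the $\kappa$ functions $n\mapsto\max\Pi_\gamma(\{n\})$ are unbounded.

(b) We may assume that $g$ is increasing. Let $Z_\xi(g)\in W$ and $\eta>\xi$. Every set in $W$ contains far-out $x,v\in Z_\xi(g)$ with $(x,v)\in A_\xi$. Then $x\sim_\eta v$ and $g(x)<v$. So the set in question meets every set in $W$.

(c) Choose $h$ so that $[k,h(k)]$ contains the index of an infinite column of $R$ and meets every infinite column with index at most $k$. If $Z_\eta(h)\in W$, it contains far-out $k,k'$ with $(k,k')\in A_\eta$. There is $(n,v)\in R$ with $n\in[k,h(k)]$ and $v\in[k',h(k')]$. This pair lies in $A_\eta$.

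(d) By the c.c.c. we may assume that $\mathcal G$ is a bar over $\{K_n:n<\omega\}\subseteq\mathcal K_{<\gamma}$, where the list is in $V_\gamma$ and has infinite repetitions. Consider the tree of sequences $E_0<\dots<E_{n-1}$, $E_j\in K_j$, whose union contains no member of $\mathcal G$. It is well-founded. Let $\rho$ be its rank function, with values below a countable ordinal $\sigma$, and let $c\colon\sigma\to\omega$ be an injection in $V$.

Let $h(k)$ bound $c(\rho(s))$ for all nodes $s$ inside $[0,k]$. Increase $\gamma$ so that $Z=Z_\gamma(h)\in W$. Let $\mathcal G'$ consist of the unions of sequences $E_0<\dots<E_{n-1}$, $E_j\in K_j$, for which there are no ordinals $\sigma>\sigma_0>\dots>\sigma_{n-1}$ with $c(\sigma_j)\le\max\Pi_\gamma(E_j)$ for all $j$. By König's lemma $\mathcal G'$ is a bar, and it lies in $V_{\gamma+1}$. For a node inside $Z$, the ranks of its initial segments are such ordinals. So $K=\mathcal G'{\restriction}\Pi_{\gamma+1}$ works. $\square$

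From now on moves are triples. Given $\zeta$, let $v^-$ and $v^+$ be the first and last point of the $\Pi_\zeta$-interval of $v$. For an $r$-array $a$ put
$$\operatorname{mv}(a)=\{(0,v,0):v\in\operatorname{dom}a\}\cup\{(n,v^-,a(v)_n):v\in\operatorname{dom}a,\ 1\le n\le r\}.$$
For a $\zeta$-family $H$ and $K\in\mathcal K$, let $H^K$ be the local $r$-rule consisting of those $a$ such that $\operatorname{mv}(a{\restriction}F)\notin H$ whenever $F\in K$ and $F\subseteq\operatorname{dom}a$.

**Definition 2.4.** A *system* consists of $\zeta<\kappa$, functions $e_i\in{}^\omega\omega$ for $i<\kappa$, and filters $\mathcal R_r$ of $r$-rules for $r<\omega$, with the following properties.

- **(S1)** For $Z\in W$, the arrays $a$ with $\operatorname{dom}a\subseteq Z$ and all entries $a(v)_n\le v^+$ form a member of $\mathcal R_r$. Every member of $\mathcal R_0$ is satisfied by the empty tuple.
- **(S2)** For $\Lambda\in\mathcal R_r$ there is $i<\kappa$ such that $\Lambda(\cdot,e_{i_1},\dots,e_{i_s})\in\mathcal R_{r-s}$ whenever $s\le r$ and $i_1>\dots>i_s\ge i$.
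- **(S3)** Countable subsets of $\mathcal R_r$ have $\subseteq^*$-lower bounds in $\mathcal R_r$.
- **(S4)** Call a $\zeta$-family $H$ *$r$-small* if $H^K\in\mathcal R_r$ for some $K\in\mathcal K$, and *$r$-big* otherwise. The intersection of two $r$-big families is $r$-big.

For $\beta<\kappa$ zero or a limit, $\langle e_{\beta+j}:j<\omega\rangle$ is the *block at $\beta$*.

Thus $H$ is $r$-big iff, for every $K\in\mathcal K$, every $\Lambda\in\mathcal R_r$ contains an array $a$ with $\operatorname{dom}a\in K$ and $\operatorname{mv}(a)\in H$. By (S1) this array can be taken far out. By (S1) and (S2), the family of all finite sets of moves is $r$-big.

**Fact 2.5.** *Suppose that for each $Z\in W$ and all large $i<\kappa$ we have*
$$\{v:e_i(v)\in Z\text{ and }e_i(v)\sim_\zeta v\}\in W.$$
*Then $\zeta$ and the $e_i$ belong to a system. In particular, systems exist: take $\zeta=0$ and $e_i=\mathrm{id}$.*

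*Proof.* Let $\mathcal R_r$ be generated by the rules $\Lambda_Z$, $Z\in W$, which say that $v\in Z$, $a(v)_n\in Z$ and $a(v)_n\sim_\zeta v$ for all $v\in\operatorname{dom}a$ and all $n$. Then (S1)–(S3) are immediate.

For (S4), suppose $\Lambda_Z\subseteq(H_1\cap H_2)^K$. Pull the $H_i$ back to $(r+1)\times\omega$ along the map $(0,v)\mapsto(0,v,0)$ and $(n,d)\mapsto(n,d^-,d)$ for $n\geq1$. The arrays $a(v)=(v,\dots,v)$ show that no member of $K$ inside $Z$ is full for both. By (W3), some $H_i$ avoids $K'$ on some $Z'\in W$. If $a\in\Lambda_{Z'}$ has its domain in $K'$, then $\operatorname{mv}(a)$ is the image of a $K'$-rich subset of $(r+1)\times Z'$. Hence $\Lambda_{Z'}\subseteq H_i^{K'}$. $\square$

For the rest of this section assume $\mathfrak c=\kappa$ and fix a system. A *law* is a sequence $\bar\Lambda$ with $\Lambda_r\in\mathcal R_r$ for all $r$.

**Fact 2.6.** *For every law $\bar\Lambda$ and all large limit ordinals $\beta<\kappa$ there are a law $\bar\Lambda'$ and a function $g$ with the following property. If $a\in\Lambda'_r$, $\operatorname{dom}a\cap g(l)=\emptyset$ and $l\ge j_1>\dots>j_s$, where $s\ge0$, then*
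$$a\in\Lambda_{r+s}(\cdot,e_{\beta+j_1},\dots,e_{\beta+j_s}).$$

*Proof.* For large $\beta$ all the displayed rules lie in $\mathcal R_r$. For each $r$ take a $\subseteq^*$-lower bound for them, and intersect it with the finitely many of them whose indices $j$ are all at most $r$. This is $\Lambda'_r$. For a given $l$, only finitely many cases with $r<l$ remain, and $g(l)$ can be chosen to handle them. $\square$

We call $(\bar\Lambda',g)$ a *derivative of $\bar\Lambda$ at $\beta$*.

For fixed $r$ define classes of $\zeta$-families as follows. Let $\mathcal A^0$ consist of the non-empty ones, take intersections at limit stages, and put
$$\mathcal A^{\sigma+1}=\bigl\{H\in\mathcal A^\sigma:\{t:H/t\in\mathcal A^\sigma\}\text{ is $r$-big}\bigr\}.$$
By (S1) and (S4), a $\zeta$-family containing all far-out members of the intersection of two $r$-big families is $r$-big. By induction each $\mathcal A^\sigma$ has the same closure property. Far out, $H/t$ agrees with the intersection of the $H/t'$ for thin $t'\subseteq t$. Hence $\{t:H/t\in\mathcal A^\sigma\}$ is a $\zeta$-family, and the definition makes sense at each step.

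Let $\mathcal A_r$ be the eventual value of $\mathcal A^\sigma$. If $H\in\mathcal A_r$, then $\{t:H/t\in\mathcal A_r\}$ is $r$-big. A non-empty $H\notin\mathcal A_r$ has a *rank*, namely the $\sigma$ with $H\in\mathcal A^\sigma\setminus\mathcal A^{\sigma+1}$.

Fix a continuous $\in$-chain $\langle M_\xi:\xi<\kappa\rangle$ of elementary submodels of some $H(\theta)$, each of size $\aleph_1$, including $\omega_1$ and containing all the objects above. We require that every real lies in one of them. Let $\gamma_\xi=M_\xi\cap\kappa$.

**Definition 2.7.** (a) A *stem* is a thin set of moves, each of which has the form $(0,v,0)$, or the form $(n,v,d)$ with $1\le n\le v=v^-$ and $d\le v^+$. Only finitely many stems are placed below a given number.

(b) A finite set $s$ of moves *$N$-covers* a stem $u$ if $s$ contains all moves of $u$ with label at most $N$ and, for every other move of $u$, contains a move with label $0$ in the same $\Pi_\zeta$-interval.

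(c) There are two kinds of *promises*.

- A *side promise* is a triple $(N,H,m)$ with $H\in\mathcal A_N$ and $m=m^-$. A stem keeps it if its part placed in $[m,\infty)$ is $N$-covered by some $s$ with $H/s\in\mathcal A_N$.
- A *band promise* is a pair $(\xi,m)\in\kappa\times\omega$. A stem keeps it if each of its moves $(n,v,d)$ with $v\ge m$ and $(n,v)\in A_{\gamma_{\xi+1}}$ satisfies $d\in\bigcup_{j\ge n}\operatorname{ran}(e_{\gamma_\xi+j})$.

(d) The forcing $Q$ consists of the triples $(t,m,\mathcal B)$ such that $m=m^-$, $\mathcal B$ is a finite set of promises, and $t$ is a stem placed below $m$ that keeps them. We let $(t,m,\mathcal B)\le(t',m',\mathcal B')$ if $m\le m'$, $\mathcal B\subseteq\mathcal B'$, and $t$ is the part of $t'$ placed below $m$.

Conditions with the same $t$ and $m$ have a common extension, so $Q$ is $\sigma$-centred.

**Lemma 2.8.** *Let $p=(t,m,\mathcal B)\in Q$, and let $N$ be at least the first coordinate of each side promise of $p$. For all $\Lambda\in\mathcal R_N$ and $K\in\mathcal K$ there are arbitrarily far-out $a\in\Lambda$ with $\operatorname{dom}a\in K$ and with the following property: if $\operatorname{mv}(a)$ $N$-covers a stem $u$, then $t\cup u$ keeps all side promises of $p$.*

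*Proof.* Let $s_j$ witness that $t$ keeps $(N_j,H_j,m_j)$. The family
$$G_j=\{s:(H_j/s_j)/s\in\mathcal A_{N_j}\}$$
is $N_j$-big. Let $G'_j$ consist of the sets whose part with labels at most $N_j$ is in $G_j$. Then $G_j'$ is $N$-big, since otherwise substitution as in (S2) would show that $G_j$ is $N_j$-small.

By (S4) there is a far-out $a\in\Lambda$ with domain in $K$ and $\operatorname{mv}(a)\in\bigcap_jG_j'$. The union of $s_j$ and the part of $\operatorname{mv}(a)$ with labels at most $N_j$ witnesses that $t\cup u$ keeps the $j$-th promise. $\square$

The generic filter yields a set $T$, consisting of the places of the moves with label $0$. It also yields a partial function $y$ on $\omega\times\omega$, where $y(n,v)=d$ if $n\geq1$ and the move $(n,v,d)$ occurs. Far out, a band promise does not affect labels at most $N$. So Lemma 2.8 and density give the following.

1. $T$ is large, and $T\subseteq^*Z$ for all $Z\in W$.
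2. Every column of $\operatorname{dom}y$ with positive index is infinite.
3. For each $\xi<\kappa$, almost all $(n,v)\in A_{\gamma_{\xi+1}}\cap\operatorname{dom}y$ satisfy $y(n,v)\in\bigcup_{j\ge n}\operatorname{ran}(e_{\gamma_\xi+j})$.

For the inclusion in (1), use the family $H$ of all sets whose moves with label $0$ are placed in $Z$. It is $0$-big, and $H/t\supseteq H$ for $t\in H$. Hence $H\in\mathcal A_0$.

**Main Lemma 2.9.** *$Q$ forces that all functions are tame.*

*Proof.* Let $\dot h$ be a name for a function. Take an elementary submodel $M$ of size $\aleph_1$ of a larger $H(\theta')$, including $\omega_1$ and containing $\dot h$, $Q$, the chain and the other objects above. Let $\gamma=M\cap\kappa$. The reals of $M$ lie in $M_\gamma$.

Fix $p=(t,m,\mathcal B)$ and $K\in\mathcal K$. We find an arbitrarily far-out $E\in K$ and $q\ge p$ forcing $E\subseteq\Pi_\gamma(Z_\gamma(\dot h))$. Let $\mathcal B_0\in M$ be the set of band promises of $p$ with index below $\gamma$.

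A stem $u$ placed in $[k,\infty)$ is a *decider* for a condition $(t',k,\mathcal B')$ if some extension of it with stem $t'\cup u$ decides $\dot h(k)$. In $M$, extend $\mathcal B_0$ to a sequence $\langle\mathcal B_i:i<\omega\rangle$ of finite sets of promises such that every decider for a condition $(t',k,\mathcal B_i)$ is witnessed by a condition $(t'\cup u,m',\mathcal B_{i'})$. Fix these witnesses in $M$.

*Subclaim 1.* In $M$ there are a law $\bar\Lambda$ and a countable $\mathcal C\subseteq\mathcal K$ with the following property. For every condition $(t',k,\mathcal B_i)$, every $\mathcal C$-large set has a finite subset $F$ such that $\operatorname{mv}(a)$ $k$-covers a decider for all $a\in\Lambda_k$ with domain $F$.

Why? Let $H$ be the $\zeta$-family of sets that $k$-cover no decider for this condition. Then $H\notin\mathcal A_k$. Otherwise we could add the promise $(k,H,k)$, and no further extension would decide $\dot h(k)$.

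If $H/s$ has rank $\sigma$, then $G_s=\{s':(H/s)/s'\in\mathcal A^\sigma\}$ is $k$-small, say $(G_s)^{K_s}\in\mathcal R_k$. Let $\mathcal C$ consist of all these $K_s$, for all the countably many conditions in question. Let $\Lambda_k$ be a $\subseteq^*$-lower bound of all the corresponding $k$-rules, and let it also require $a(v)_n\le v^+$.

Consider a $k$-tuple of functions on a $\mathcal C$-large set with all its finite restrictions in $\Lambda_k$. Starting with $s=\emptyset$, repeatedly add to $s$ the moves of its restriction to a far-out member of $K_s$. The rank of $H/s$ drops each time, so eventually $s\notin H$. König's lemma now gives $F$.

In $M$ fix a derivative $(\bar\Lambda^1,g_0)$ of $\bar\Lambda$ at some $\beta$. Let $\mathcal G$ consist of the finite sets $\{x\}\cup F$, with $F\ne\emptyset$, such that for $k=x^++1$:

- $\min F\ge\max(k,g_0(2k))$;
- $F$ is as in Subclaim 1 for all conditions $(t',k,\mathcal B_i)$ with $i\le k$.

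This is a bar over $\mathcal C$. Take $K^*$ and $Z^*$ in $M$ for it, as in 2.3(d). Then $K^*\in\mathcal K_{<\gamma}$.

Choose $g\in M$ so that $g(x)$ bounds $m'$, $i'$ and the value forced on $\dot h(k)$, for all the fixed witnesses with $k,i\le x$ and $u$ placed in $[0,x]$. By elementarity and (W2), $Z_\gamma(g)\in W$.

We now turn to the part of $p$ outside $M$. Let $\xi_1<\dots<\xi_s$ be the indices at least $\gamma$ of its band promises. By strengthening $p$ we may assume $s\ge1$. Successively choose a derivative
$$(\bar\Lambda^{j+1},g_j)\in M_{\xi_j+1}\quad\text{of}\quad\bar\Lambda^j\in M_{\xi_j}\quad\text{at }\gamma_{\xi_j}.$$
Let $l_j(v)$ be the first point of the $\Pi_{\gamma_{\xi_j+1}}$-interval of $v$. By 2.3(b) and elementarity,
$$Y=\{v\in Z^*\cap Z_\gamma(g):g_j(2l_j(v))\le v\text{ for }1\le j\le s\}\in W.$$

By Fact 1.2 take $K^{**}\in\mathcal K$ such that every $2$-colouring of any of its members has a colour class containing members of both $K$ and $K^*$. Apply Lemma 2.8, with a sufficiently large $N$, to get a far-out $a\in\Lambda^{s+1}_N$ whose domain is a subset of $Y$ and a member of $K^{**}$.

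Colour $v\in\operatorname{dom}a$ according to whether its $\Pi_\gamma$-interval contains a member of $K^*$ inside $\operatorname{dom}a$. Only the positive colour class can contain a member of $K^*$. So this class contains some $E\in K$.

Each $I\in\Pi_\gamma$ meeting $E$ therefore contains a set $\{x_I\}\cup F_I\in\mathcal G$ inside $\operatorname{dom}a$. Put $k_I=x_I^++1$. Then $k_I\in I$.

*Subclaim 2.* For each such $I$ there is $b\in\Lambda_{k_I}$ with domain $F_I$ such that every stem $k_I$-covered by $\operatorname{mv}(b)$ is $N$-covered by $\operatorname{mv}(a)$ and keeps the band promises with indices $\xi_1,\dots,\xi_s$.

Why? Write $k=k_I$. As we are far out, the $l_j$ are constant on $I$, and
$$N+1=:l_{s+1}\le l_s\le\dots\le l_1\le k.$$
Start with $a{\restriction}F_I$ and append further coordinates, all restricted to $F_I$.

- For $j=s,\dots,1$ and $l_{j+1}\le n<l_j$, let the $n$-th coordinate be $e_{\gamma_{\xi_j}+(2l_j-n)}$. After the step for $j$, the array lies in $\Lambda^j_{l_j-1}$, by Fact 2.6 and the definition of $Y$.
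- For $l_1\le n\le k$, let the $n$-th coordinate be $e_{\beta+(2k-n)}$. Since $\min F_I\ge g_0(2k)$, the resulting array $b$ lies in $\Lambda_k$.

The assertion about $N$-covering is clear. If $v\in I$ and $(n,v)\in A_{\gamma_{\xi_j+1}}$, then $l_{j+1}\le n<l_j$, again because we are far out. So a $k$-covered move $(n,v,d)$ belongs to $\operatorname{mv}(b)$, and $d$ is a value of $e_{\gamma_{\xi_j}+(2l_j-n)}$. Since $2l_j-n\ge n$, the promise is kept.

Finally, start with $(t,m,\mathcal B_0)$ and treat the intervals $I$ meeting $E$ from left to right. Suppose we arrive at $I$ with a condition $(t',m',\mathcal B_i)$ such that $m',i\le\min I$. By the choice of $F_I$, the set $\operatorname{mv}(b)$ from Subclaim 2 $k_I$-covers a decider for $(t',k_I,\mathcal B_i)$. Pass to its fixed witness. Since $g(\max F_I)\le\max I$, this witness forces $k_I\in Z_\gamma(\dot h)$, and it satisfies the bounds needed at the next interval.

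The final stem keeps $\mathcal B_0$ by construction, the other band promises of $p$ by Subclaim 2, and the side promises of $p$ by Lemma 2.8. So we may add $\mathcal B$ to the final condition. This gives $q$. $\square$

## 3. The iteration

**Fact 3.1.** *Let $S$ be a set of at most $\aleph_1$ local $1$-rules. Suppose that, for each $K\in\mathcal K$, each finite intersection from $S$ contains arbitrarily far-out arrays with domain in $K$. Then a $\sigma$-centred forcing of size at most $\aleph_1$ adds a large set $T$ and a function that satisfies each member of $S$ on a tail of $T$.*

*Proof.* Fix partitions witnessing locality. Conditions are triples $(a,m,S_0)$, where $S_0\subseteq S$ is finite, $m$ is a common left endpoint of the corresponding partitions, and $a$ is an array with domain below $m$. An extension may enlarge $m$ and $S_0$, and may end-extend $a$ by an array from $\bigcap S_0$ with domain in $[m,\infty)$. Locality makes this relation transitive. The union of the generic arrays is the function, extended arbitrarily to $\omega$, and its original domain is $T$. $\square$

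We continue the iteration from $\kappa$ to $\lambda$, with iterands of size at most $\kappa$. Along with it we build a $\subseteq^*$-decreasing sequence $\langle T_\delta:\kappa\le\delta<\lambda\rangle$ of large sets, with $T_\delta\in V_{\delta+1}$ and $T_\kappa=\omega$. Let $W_\alpha$ be the filter generated in $V_\alpha$ by the tails of the $T_\delta$, $\delta<\alpha$. We maintain that all functions are tame. Note that $\mathfrak c=2^{\aleph_1}=\kappa$ in $V_\delta$ for $\kappa\le\delta<\lambda$.

**Limits $\delta$ of cofinality less than $\kappa$.** Apply Fact 3.1 to the rules "$\operatorname{dom}a\subseteq T_\beta$", for $\beta$ in a cofinal subset of $\delta$ of size at most $\aleph_1$. This gives $T_\delta$.

**Successors $\delta$.** Put $T=T_{\delta-1}$. We treat one of the following tasks. If its hypothesis fails, we let $T_\delta=T$.

1. For $B\subseteq\omega$, let $T_\delta$ be a large one of $T\cap B$ and $T\setminus B$.
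2. For $h\in{}^\omega\omega$, let $T_\delta$ be a large set of the form $T\cap Z_\gamma(h)$, using Lemma 1.4.
3. For $\zeta,r,K,H_1,H_2$ as in (W3), suppose that a tail of $T$ contains no member of $K$ full for both $H_i$. By Lemma 1.6 and Fact 1.2(c) there is one $i$ such that, for every $L\in\mathcal K$, the set $T$ contains arbitrarily far-out members of $L$ on which $H_i$ avoids $K'$. Apply Fact 3.1 to the local rule "$\operatorname{dom}a\subseteq T$ and $H_i$ avoids $K'$ on $\operatorname{dom}a$".
4. For a set $S$ of $\aleph_1$ local $1$-rules, suppose that any finitely many are satisfied by one function on a tail of $T$. Apply Fact 3.1 to $S$ together with "$\operatorname{dom}a\subseteq T$".

By bookkeeping, every task in $V_{\delta+\kappa}$ is treated cofinally often below $\delta+\kappa$, for each $\delta\ge\kappa$. Hence $W_\alpha$ is suitable in $V_\alpha$ whenever $\kappa<\alpha\le\lambda$ and $\operatorname{cf}\alpha\ge\kappa$.

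**Limits $\alpha>\kappa$ of cofinality $\kappa$.** Force with $Q$ for some system relative to $W_\alpha$, and let $T_\alpha$ be the generic set $T$. The system is chosen as follows. Decode the $\alpha$-th term of the diamond sequence by a fixed bijection between $\lambda$ and $H(\lambda)^V$. Suppose the result names a set $\mathcal S\in V_\alpha$, and $V_\alpha$ contains a system all of whose pairs of blocks at different ordinals belong to $\mathcal S$. Then use such a system. Otherwise use any system.

**Lemma 3.2.** *For $\kappa\le\delta\le\lambda$, all functions in $V_\delta$ are tame.*

*Proof.* Tameness of a given function is absolute, and the steps using $Q$ are covered by the Main Lemma. For the other steps we use the following observation. Suppose an increasing sequence of conditions interprets $\dot h$ as $h$, and $\Pi_\gamma(Z_\gamma(h))$ is large. Then for each $K$ and $m$, some condition in the sequence forces that $\Pi_\gamma(Z_\gamma(\dot h))\setminus m$ contains a member of $K$.

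For an iterand of size at most $\aleph_1$, choose an interpretation above each condition, and one $\gamma$ that works for all of them.

For $\delta=\sup_n\delta_n$, choose in each $V_{\delta_n}$ an interpretation of $\dot h$ in the remainder forcing. By the c.c.c., one $\gamma$ is forced to work for all of them. Every condition has its support below some $\delta_n$, so $\gamma$ is forced to work for $\dot h$.

At limits of uncountable cofinality no reals appear. $\square$

From now on $W=W_\lambda$. In $V_\lambda$ we have $\mathfrak b=\aleph_2$ by 2.3(a). Any $\aleph_2$ sets leave some $T_\delta$ unsplit, so $\mathfrak s=\mathfrak c=\aleph_3$.

## 4. The effect on first countable spaces

Work in $V_\lambda=V[G]$. Let $X$ be first countable and countably compact, and let $\varphi\colon\omega\to X$.

A block $\langle e_{\beta+j}:j<\omega\rangle$ *converges to $z$* if every neighbourhood of $z$ includes $\varphi[\operatorname{ran}e_{\beta+j}]$ for almost all $j$. A system is *$\varphi$-separated* if its blocks converge to pairwise different points.

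We use models $N\prec H(\theta)^V$ that contain the iteration, the fixed bijection and all relevant names. We require that $|N|=\kappa$, that $N$ is closed under $\omega_1$-sequences in $V$, and that $\alpha=N\cap\lambda$ is an ordinal of cofinality $\kappa$. By GCH, these $\alpha$ include all points of cofinality $\kappa$ in some club.

By the usual facts on c.c.c. forcing, $N[G]\prec H(\theta)^{V_\lambda}$. Its transitive collapse $N^*$ belongs to $V_\alpha$ and is closed under $\omega_1$-sequences there. The collapse fixes reals and sends $W$ to $W_\alpha$.

**Lemma 4.1.** *Given $X$, $\varphi$ and finitely many further names, there is such an $N$ for which $V_\alpha$ contains no $\varphi$-separated system relative to $W_\alpha$.*

*Proof.* Let $\mathcal S$ be the set of pairs of $\omega$-sequences of functions that converge to different points. Take a name $\dot{\mathcal S}\subseteq H(\lambda)^V$ for it, listing all conditions that force a given nice name into $\mathcal S$. Then $\dot{\mathcal S}\cap N$ names $\mathcal S\cap V_\alpha$. Choose $N$ so that the diamond sequence guesses this name at $\alpha$.

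Suppose that $V_\alpha$ contains a $\varphi$-separated system. Then such a system was used at stage $\alpha$. Let $y$ be the generic function, and let $z_\xi$ be the limit of the block at $\gamma_\xi$. For $n\geq1$ let $x_n$ be a cluster point of $\varphi\circ y$ along the $n$-th column of $\operatorname{dom}y$. Let $x$ be a cluster point of $\langle x_n:n\geq1\rangle$.

For every open $O\ni x$, the set $(\varphi\circ y)^{-1}[O]$ has infinitely many infinite columns. By 2.3(c) and first countability, for all large $\xi$ every such set meets $A_{\gamma_{\xi+1}}$ infinitely. On the other hand, bands have finite columns, so property (3) of $y$ shows that $\varphi\circ y$ converges to $z_\xi$ along $A_{\gamma_{\xi+1}}$. Hence $z_\xi=x$ for all large $\xi$, a contradiction. $\square$

**Conclusion 4.2.** *Every sequence $\varphi$ in $X$ has a $W$-limit.*

*Proof.* Suppose not. For $\kappa\le\delta<\lambda$ choose an infinite $P_\delta\subseteq T_\delta$ along which $\varphi$ converges, say to $z_\delta$. Each point of $X$ has a neighbourhood whose preimage is almost disjoint from all late $T_\delta$. So each point equals $z_\delta$ for only boundedly many $\delta$.

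Applying (W2) to $k\mapsto\min(P_\delta\setminus k)$ gives some $\zeta$ with $\Pi_\zeta(P_\delta)\in W$. Take an unbounded $D\subseteq\lambda$ on which $\zeta$ is constant and the $z_\delta$ are pairwise different. Take $N$ from Lemma 4.1, containing names for these objects.

In $V_\alpha$ choose an increasing sequence $\langle\delta_\xi:\xi<\kappa\rangle$ in $D$ that is cofinal in $\alpha$, and put
$$e_{\omega\cdot\xi+j}(v)=\min\bigl(P_{\delta_\xi}\setminus\max(j,v^-)\bigr).$$
By Fact 2.5 these functions belong to a system in $V_\alpha$. It is $\varphi$-separated, a contradiction. $\square$

Assume now that $\operatorname{ran}\varphi$ is dense and $X$ is not compact. We shall again contradict Lemma 4.1.

We fix a filter $\mathcal F$ of closed sets with empty intersection.

- *Case 1:* there is a decreasing sequence $\langle F_i:i<\omega_1\rangle$ of non-empty closed sets with empty intersection. Let it generate $\mathcal F$.
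- *Case 2:* there is no such sequence. Let $\mathcal F$ be a maximal filter of closed sets with empty intersection.

Call a set *positive* if its closure meets every member of $\mathcal F$. If a finite union is positive, so is one of its terms. By countable compactness, a decreasing $\omega$-sequence of closed positive sets has positive intersection. By regularity, every point has a neighbourhood that is not positive.

**Fact 4.3.** *Suppose that at each step $i<\omega_1$ we are given a closed positive set $P_i$, possibly depending on our earlier choices. Then we can choose $z_i\in P_i$ so that every tail $\{z_i:j\le i<\omega_1\}$ is positive.*

*Proof.* In Case 1 choose $z_i\in P_i\cap F_i$.

In Case 2 the closed positive sets are exactly the members of $\mathcal F$, so $\mathcal F$ is countably complete. Whenever a segment $\{z_l:j\le l<i\}$ is not positive, fix a member of $\mathcal F$ that misses its closure, and choose all points from step $i$ on inside that member. Only countably many restrictions apply at each step.

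Suppose the tail from $j$ is not positive. Since we are in Case 2, the closures of all tails have a common point. By first countability it lies in the closure of some segment $\{z_l:j\le l<i\}$. But that closure misses the closure of the tail from $i$, a contradiction. $\square$

A *selector* is a function $e$ with $e(v)\le v$ for all $v$. Let $z(e)$ be the $W$-limit of $\varphi\circ e$, which exists by Conclusion 4.2.

An ultrafilter $\mathcal D$ on the selectors is *good* if it has a member of size at most $\aleph_1$ and $z[A]$ is positive for all $A\in\mathcal D$. We fix one such small member and call it the *support* of $\mathcal D$. Good ultrafilters exist, because the selectors $v\mapsto\min(d,v)$, $d<\omega$, have a dense set of limits.

Let $\operatorname{tp}(\mathcal D)$ be the set of local rules $\Lambda$, of any arity $r$, such that
$$(\forall^{\mathcal D}x_1)\cdots(\forall^{\mathcal D}x_r)\quad (x_1,\dots,x_r)\text{ satisfies }\Lambda .$$
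Here $\forall^{\mathcal D}$ means "for $\mathcal D$-almost all". In each arity, $\operatorname{tp}(\mathcal D)$ is closed under finite intersections and local supersets.

**Lemma 4.4.** *Let $\mathcal D$ be good, and let $S\subseteq\operatorname{tp}(\mathcal D)$ have size at most $\aleph_1$. Then there are a good $\mathcal D'$ and a set $S'$ of size at most $\aleph_1$ such that $S\subseteq S'\subseteq\operatorname{tp}(\mathcal D')$ and, for each $r$, every countable set of $r$-rules from $S$ has a $\subseteq^*$-lower bound in $S'$.*

*Proof.* Write $S$ as an increasing union of countable sets $S^i$, $i<\omega_1$. We choose selectors $x_{i,n}$, $n<\omega$, by recursion on $i$.

At step $i$ consider the countably many sets
$$\{x:\Lambda(\bar x,x,\cdot)\in\operatorname{tp}(\mathcal D)\}\in\mathcal D,$$
where $\Lambda\in S^i$, $\bar x$ is a tuple of selectors already chosen that is shorter than the arity of $\Lambda$, and $\Lambda(\bar x,\cdot)\in\operatorname{tp}(\mathcal D)$. Let $\langle B_n:n<\omega\rangle$ be a decreasing sequence in $\mathcal D$ that is eventually inside each of these sets. Choose $z_i\in\bigcap_n\overline{z[B_n]}$ according to Fact 4.3. Let $\langle O_{i,n}:n<\omega\rangle$ be a decreasing open base at $z_i$, and pick $x_{i,n}\in B_n$ with $z(x_{i,n})\in O_{i,n}$.

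For $i_1<\dots<i_r$ and every $r$-rule $\Lambda\in S^{i_1}$ we then have
$$(\forall^\infty n_1)\cdots(\forall^\infty n_r)\quad(x_{i_1,n_1},\dots,x_{i_r,n_r})\text{ satisfies }\Lambda .$$
By (W1) and $\mathfrak b>\aleph_1$, there are one $Z\in W$ and one increasing function $\psi$, with $\psi(n)>n$ for all $n$, such that:

- for all such $\Lambda$ and $i_1,\dots,i_r$, the displayed tuple satisfies $\Lambda$ on $Z\setminus\psi(n_r)$, provided $n_1$ is large enough and $n_{s+1}\ge\psi(n_s)$ for all $s<r$;
- for each $i$ and almost all $n$, $\varphi\circ x_{i,n}$ maps $Z\setminus\psi(n)$ into $O_{i,n}$.

Take $\xi$ such that $\Pi_\xi$ is eventually coarser than the partition of each rule in $S$. For $I\in\Pi_\xi$, let $h(I)$ be the largest $l$ with $\psi^{l+1}(0)\le\min I$, or $0$ if there is none. By diagonalization choose a $<^*$-increasing sequence of functions $h_i\le h$, $i<\omega_1$, such that both $h_i$ and $h-h_i$ tend to infinity. Put
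$$w_i(v)=x_{i,n}(v),\qquad\text{where }v\in I\in\Pi_\xi\text{ and }n=\psi^{h_i(I)}(0).$$
Then $z(w_i)=z_i$. By locality, $(w_{i_1},\dots,w_{i_r})$ satisfies each $r$-rule in $S^{i_1}$ on a tail of $Z$, whenever $i_1<\dots<i_r$.

All tails of $\langle z_i:i<\omega_1\rangle$ are positive. So there is a good $\mathcal D'$ containing all tails of $\langle w_i:i<\omega_1\rangle$, and then $S\subseteq\operatorname{tp}(\mathcal D')$.

Finally fix $i$ and $r$, and list the $r$-rules in $S^i$ as $\Lambda^j$, $j<\omega$. For a function $g$, let
$$\Lambda=\{a:a{\restriction}[g(j),\infty)\in\Lambda^j\text{ for all }j\}.$$
If $g$ grows fast enough, $\Lambda$ is local with respect to $\Pi_\xi$. Since $\mathfrak b>\aleph_1$, we can also choose $g$ so that all tuples $(w_{i_1},\dots,w_{i_r})$ with $i\le i_1<\dots<i_r$ satisfy $\Lambda$. Then $\Lambda\in\operatorname{tp}(\mathcal D')$. Adding these rules to $S$ gives $S'$. $\square$

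**Lemma 4.5.** *If $N$ is as described before Lemma 4.1 and contains names for $X$, $\varphi$ and $\mathcal F$, then $V_\alpha$ contains a $\varphi$-separated system relative to $W_\alpha$.*

*Proof.* We carry out a recursion of length $\kappa$ in $V_\alpha$. Its proper initial segments belong to $N^*$, and each step is performed in $N^*$, where everything proved above about $X$ holds. We suppress the collapsing map from the notation. In $V_\alpha$, list all local rules in a sequence of length $\kappa$.

We construct good ultrafilters $\mathcal D_i$, increasing sets $S_i\subseteq\operatorname{tp}(\mathcal D_i)$ of size at most $\aleph_1$, and selectors $e_i$. Start with any good $\mathcal D_0$ and $S_0=\emptyset$.

*Successor steps.* Consider the $1$-rules in $\operatorname{tp}(\mathcal D_i)$ of the form $\Lambda(\bar x,\cdot)$, where $\Lambda\in S_i$ and $\bar x$ is a tuple from the support of $\mathcal D_i$. By (W4), some $e_i$ satisfies all of them, together with the rule "$a(v)\le v$". After a change outside a set in $W$, $e_i$ is a selector. By the definition of $\operatorname{tp}$,
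$$\Lambda(\cdot,e_i)\in\operatorname{tp}(\mathcal D_i)\quad\text{for every }\Lambda\in S_i\text{ of positive arity}.$$
Add the following members of $\operatorname{tp}(\mathcal D_i)$ to $S_i$.

- **(i)** All these rules $\Lambda(\cdot,e_i)$.
- **(ii)** All rules $\Lambda(x,\cdot)\in\operatorname{tp}(\mathcal D_i)$ with $\Lambda\in S_i$ and $x$ in the support of $\mathcal D_i$.
- **(iii)** Those of the first $i$ listed rules that lie in $\operatorname{tp}(\mathcal D_i)$.
- **(iv)** If $i=\beta+\omega$ with $\beta$ zero or a limit, one further rule. Choose a convergent subsequence of $\langle z(e_{\beta+j}):j<\omega\rangle$, with limit $z^\beta$, and an open $O\ni z^\beta$ that is not positive. Add the rule "$\varphi(a(v))\notin O$ for all $v\in\operatorname{dom}a$".

Apply Lemma 4.4 to the enlarged set to get $\mathcal D_{i+1}$ and $S_{i+1}$.

*Limit steps.* Let $S_i=\bigcup_{j<i}S_j$. Take an ultrafilter $\mathcal U$ on $i$ containing all final segments, and put
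$$\mathcal D_i=\{A:\{j<i:A\in\mathcal D_j\}\in\mathcal U\}.$$
This ultrafilter is good. We check $S_i\subseteq\operatorname{tp}(\mathcal D_i)$ by induction on the arity, arity $0$ being trivial. Let $\Lambda\in S_i$. By (ii), for all large $j<i$ and $\mathcal D_j$-almost all $x$ we have $\Lambda(x,\cdot)\in S_i$. By the induction hypothesis these rules lie in $\operatorname{tp}(\mathcal D_i)$. Hence $\Lambda\in\operatorname{tp}(\mathcal D_i)$.

Let $\zeta=0$, and let $\mathcal R_r$ be generated by the $r$-rules in $\bigcup_{i<\kappa}S_i$. Then (S1) follows from (iii), (S2) from (i), and (S3) from Lemma 4.4.

For (S4), suppose $(H_1\cap H_2)^K\in\mathcal R_r$, and let $K'=K'(0,0,K)$. If a tuple $\bar x$ satisfies $(H_1\cap H_2)^K$, apply (W3) to the two hereditary families $\{F:\operatorname{mv}(\bar x{\restriction}F)\in H_j\}$. It shows that $\bar x$ satisfies $H_1^{K'}$ or $H_2^{K'}$. So for every large $i$, one of these two rules lies in $\operatorname{tp}(\mathcal D_i)$. By (iii), one of them lies in $\mathcal R_r$. Thus we have a system.

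Replace each block by the subsequence chosen in (iv). Change its members outside sets in $W$ so that the block converges to $z^\beta$; this is possible by first countability. Neither operation affects (S1)–(S4). Finally, the rule added in (iv) is satisfied by every $e_j$ with $j>\beta+\omega$. So $z^{\beta'}\notin O$ for all $\beta'>\beta$, and the points $z^\beta$ are pairwise different. $\square$

Lemmas 4.1 and 4.5 contradict each other, so the assumption made after Conclusion 4.2 is false. This proves the Main Theorem:

**Conclusion 4.6.** *In $V_\lambda$ we have $\mathfrak b=\aleph_2$ and $\mathfrak s=\mathfrak c=\aleph_3$, and every separable, first countable, countably compact space is compact.*

**Conclusion 4.7.** *In $V_\lambda$, every product of first countable, countably compact spaces is countably compact.*

*Proof.* By Conclusion 4.6, countable subsets of the factors have compact closures. So every countable subset of the product lies in a product of compact sets. $\square$

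The topological statements in Conclusions 4.6 and 4.7 both fail under $\mathfrak b=\mathfrak c$ [vD]. Hence both are independent of ZFC.
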